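\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\tO}{\widetilde O}
\newcommand{\hO}{\widehat O}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mk}{\mathrm{mk}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\alg}[1]{\mathtt{#1}}

\title{Parallel Vertex Connectivity in $m^{1+o(1)}k^{\omega-2}$ Work\\ and Subpolynomial Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized {\sf PRAM} algorithm for $k$-vertex connectivity in undirected graphs with $(m+nk^{\omega-1})\,n^{o(1)}$ work and $n^{o(1)}$ depth, for every $k$. Here $\omega\le 9/4$ is the matrix multiplication exponent, so the problem can be solved in $m^{1+o(1)}k^{1/4}$ work. Earlier algorithms needed $\tO(mk^{12})$ work and $\tO(k^3)$ depth [Jiang, Yun 2025], or $n^{\omega+o(1)}$ work for subpolynomial depth [Blikstad, Jiang, Mukhopadhyay, Yingchareonthawornchai 2025]. Our work bound matches the cost of testing $n/k$ bipartite graphs on $k$ vertices for perfect matchings by matrix multiplication, a task that reduces to $k$-vertex connectivity.
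\end{abstract}

\section{Introduction}

The vertex connectivity $\kappa$ of a simple undirected graph with $n$ vertices and $m$ edges is the least number of vertices whose deletion leaves a disconnected graph or a single vertex. In the \emph{$k$-vertex connectivity} problem we must find such a set of size less than $k$, or report that $\kappa\ge k$. Sequential algorithms solve it in $\tO(mk^2)$ time \cite{FNYSY} and in $m^{1+o(1)}$ time \cite{LNPSY,CKLPGS}.

\paragraph{Parallel computing.} We use the {\sf PRAM} model. \emph{Work} counts all operations, and \emph{depth} counts those on a longest chain of dependencies. The goal is subpolynomial depth with as little work as possible.

\paragraph{Existing results (Table~\ref{tab}).} Near-linear work with polylogarithmic depth was long known only for $k\le3$ \cite{MR}. Jiang and Yun \cite{JY} obtained it for all $k=\polylog(n)$. Their depth grows as $k^3$ and their work as $k^{12}$. When $k$ is polynomial in $n$, the best published work bound at subpolynomial depth is, to our knowledge, $n^{\omega+o(1)}$ \cite{BJMY}. This is at least quadratic however sparse the graph is.

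\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Setting}&\textbf{Work}&\textbf{Depth}&\textbf{Reference}\\\hline
$k\le 3$&$\tO(m)$&$\tO(1)$&\cite{MR}\\
Any $k$&$\tO(n^2k^4)$&$\tO(k^2)$&\cite{CKT}\\
Any $k$&$mn^{1/2+o(1)}$&$n^{1/2+o(1)}$&\cite{BJMY}\\
Any $k$&$n^{\omega+o(1)}$&$n^{o(1)}$&\cite{BJMY}\\
Any $k$&$\tO(mk^{12})$&$\tO(k^3)$&\cite{JY}\\\hline
Any $k$&$(m+nk^{\omega-1})\,n^{o(1)}$&$n^{o(1)}$&\textbf{This paper}\\\hline
\end{tabular}
\caption{Parallel algorithms for $k$-vertex connectivity.}\label{tab}
\end{table}

\paragraph{Our results.} We remove $k$ from the depth and lower its exponent in the work from $12$ to $\omega-2$. This is at most $1/4$ by \cite{OAI,Pass}.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
For every $k$, a randomized {\sf PRAM} algorithm solves $k$-vertex connectivity in $(m+nk^{\omega-1})\,n^{o(1)}$ work and $n^{o(1)}$ depth. A minimum vertex cut of a connected graph can be found in $m^{1+o(1)}\kappa^{\omega-2}$ work and $n^{o(1)}$ depth.
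\end{theorem}

The second statement follows from Theorem~\ref{thm:main} by doubling $k$, since $m\ge n\kappa/2$. The first bound also holds for finding a minimum $(s,t)$-separator of size less than $k$ (Lemma~\ref{lem:st}). For $k=\polylog(n)$, the algorithm of \cite{JY} remains better by an $n^{o(1)}$ factor.

\subsection{Technical Overview}

\paragraph{The matching barrier.} Extending a reduction in \cite{BJMY}, Jiang and Yun \cite{JY} chain $\Theta(n/k)$ bipartite graphs with $k$ vertices per side into one graph with $O(nk)$ edges. That graph is $k$-connected exactly when every bipartite graph has a perfect matching. Testing each one by a determinant costs $nk^{\omega-1+o(1)}$ work in total, which is our bound.

So a polynomial improvement of our work bound at subpolynomial depth, for any $k=n^{\Omega(1)}$, would beat matrix multiplication on batches of dense matching instances. This is a barrier and not an unconditional lower bound. If $\omega=2$, our algorithm has almost-linear work for every $k$.

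\paragraph{Our technique: enclosing the exact cuts.} The algorithm of \cite{JY} tells $k-1$ from $k$ by running multiplicative weight updates to accuracy $\Theta(1/k)$, which takes $\tO(k^3)$ rounds. We never use accuracy finer than $1/\polylog(n)$. This accuracy cannot identify a minimum cut, but we show that it can \emph{enclose} one. In almost-linear work we find a $1.1$-approximate minimum $(s,t)$-cut whose $s$-side contains the $s$-side of every exact minimum cut. Repeated enclosure reduces the problem to linear algebra on matrices of order $kn^{o(1)}$.

\paragraph{Ideas from earlier work.} Approximate flows come from Haeupler, Jiang, Long, Saranurak and Wang \cite{HJLSW}. Lemma~\ref{lem:fair} is a one-sided vertex analogue of the fair cuts of \cite{LNPS}. Its proof uses length updates in the style of \cite{GK} and threshold rounding, both of which also appear in \cite{JY}. Our outer framework follows \cite{LNPSY,BJMY}, including the common-neighborhood clusters of \cite{BJMY} and their use in speeding up rank computations. Those papers compute isolating cuts \cite{LP} by exact flows of unbounded value, a step that Lemma~\ref{lem:iso} replaces. Covering small separators by a graph of low treewidth is due to Marx, O'Sullivan and Razgon \cite{MOR}. Other tools are credited where they are used.

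\section{Overview}

\subsection{Enclosing Minimum Cuts}
Let $(L,S,R)$ be an unknown minimum $(s,t)$-cut. We shrink a set $C\ni t$ until it misses $S$, while its boundary $N(C)$ barely grows. Let $j=|S\cap C|$. Minimality of $S$ forces at least $j$ boundary vertices to lie in $L$. If we route the whole boundary to $t$ with congestion $O(\log n)$, the paths therefore meet $\Omega(j/\log n)$ vertices of $S$.

We do not know where on the paths these vertices are, so we run a binary search on all paths at once. Each step offers a small reward for removing certain path vertices from $C$. Collecting the rewards in $L\cup S$ costs nothing, so a locally near-optimal $C$ collects almost all of them. All errors are proportional to $j$ rather than to $|S|$. Hence $j$ falls geometrically to zero.

\subsection{From Global Cuts to $(s,t)$-Cuts}
Sample terminals so that the small side $L$ of a minimum cut contains exactly one. Split them into groups and enclose each group against the others. A counting argument shows that the set of vertices lying in three or more enclosures has a small boundary. If $L$ avoids this set, it lies in one of a family of sets with overlap two. Otherwise we pass to an instance whose total cut value is three times smaller.

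\subsection{Exact $(s,t)$-Cuts}
A part of the graph either has a small balanced separator or contains a large well-linked set. In the second case we place sinks in the well-linked set and use enclosure to certify that most of the part lies on one side of the cut. That portion can be discarded. What remains has a separator decomposition of width $kn^{o(1)}$, and nested dissection finds its minimum cut.

\section{Preliminaries}

\paragraph{Conventions.} Throughout, $n$ is the number of vertices of the input graph, and it exceeds a large constant. The symbols $\tO$ and $\hO$ hide factors $\polylog(n)$ and $n^{o(1)}$. Guarantees of subroutines hold with high probability (w.h.p.) in $n$, also on small auxiliary graphs. All accuracy parameters are at least $1/\polylog(n)$. We put $r=\lceil2^{\sqrt{\log n}}\rceil$ and ignore integer rounding of large parameters.

\paragraph{Graphs and cuts.} For a graph $F$, let $|F|$ be its number of vertices plus edges. For a vertex set $X$, let $N(X)$ be the set of its neighbors outside $X$. Put $N[X]=X\cup N(X)$ and $\vol(X)=\sum_{v\in X}(1+\deg v)$. The function $|N(X)|=|N[X]|-|X|$ is submodular. For a vector $x$, we write $x(X)=\sum_{v\in X}x_v$.

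An \emph{$(s,t)$-cut} is a partition $(L,S,R)$ of the vertices with $s\in L$, $t\in R$ and no edge between $L$ and $R$. Its \emph{separator} is $S$ and its size is $|S|$. For disjoint nonadjacent sets $A,B$, let
\[\lambda(A,B)=\min\{|N(X)|:A\subseteq X,\ N[X]\cap B=\emptyset\}.\]

\begin{lemma}\label{lem:tight}
If $(L,S,R)$ is a minimum $(s,t)$-cut and $s\notin N[D]$, then $|N(D)\cap L|\ge|S\cap D|$.
\end{lemma}
\begin{proof}
The set $L\setminus N[D]$ contains $s$, and its neighbors lie in $(S\setminus D)\cup(N(D)\cap L)$. The latter set thus separates $s$ from $t$, so it has at least $|S|$ vertices.
\end{proof}

Borrowing a term from edge connectivity, call a nonempty set $L$ \emph{extreme} if $|N(X)|\ge|N(L)|$ for all nonempty $X\subseteq L$. Each side of a global minimum vertex cut is extreme. An extreme set stays extreme when a set $H$ disjoint from it is deleted, because $N(X)\cap H\subseteq N(L)\cap H$.

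\paragraph{Known algorithms.} Sorting, prefix sums, pointer jumping and connected components take near-linear work and $\tO(1)$ depth. We also use the following results.

\begin{theorem}[{\cite[Theorem 1.1]{HJLSW}}]\label{thm:flow}
Let $F$ be undirected, with polynomially bounded nonnegative integer capacities and costs on vertices and edges. Given $s,t$, a cost budget and an accuracy $\delta$, one can find a feasible $(s,t)$-flow within the budget whose value is at least $1-\delta$ times that of the best such flow. This takes $\hO(|F|)$ work and $\hO(1)$ depth.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{RHMGZ}}, after scaling]\label{thm:pot}
Let $F$ be connected and undirected, with polynomially bounded nonnegative integer edge lengths. Given $t$ and $\delta$, one can find $\phi$ with $\phi(t)=0$, $\phi(v)\ge(1-\delta)\,\mathrm{dist}(v,t)$ for all $v$, and $|\phi(u)-\phi(v)|\le\mathrm{length}(uv)$ for all edges. This takes $\tO(|F|)$ work and $\tO(1)$ depth.
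\end{theorem}

To use these two theorems on a small graph, pad it to size $r$. For Theorem~\ref{thm:flow}, also keep the best feasible result of $O(\log n)$ runs. This costs an $\hO(1)$ factor.

\begin{theorem}[Cut-matching game \cite{KRV}]\label{thm:krv}
On a set of even size $q\le n$, a randomized player can play $h=\Theta(\log^2n)$ rounds as follows. In each round it names a bisection, using $\tO(q)$ work and $\tO(1)$ depth, and receives an arbitrary perfect matching across it. Consider the walk that in step $i$ crosses its edge of the $i$th matching with probability $1/2$. W.h.p., this walk goes from any start to any end with probability at least $1/(2q)$.
\end{theorem}

\begin{theorem}[\cite{BJMY}]\label{thm:dense}
A minimum vertex cut can be found in $\hO(n^\omega)$ work and $\hO(1)$ depth.
\end{theorem}

\paragraph{Linear algebra.} We work modulo a prime of size $n^{c}$ for a large constant $c$. The exponent $\omega$ is taken in characteristic zero; a rational bilinear algorithm is valid modulo all large primes. The rank, inverse and kernel of a matrix of order $q$ take $\hO(q^\omega)$ work and $\tO(1)$ depth \cite{KP}. Fill a fixed pattern of matrix entries with independent random values. By the Schwartz--Zippel lemma, the rank then equals the size of a maximum matching of the pattern w.h.p.\ \cite{Lov}.

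\paragraph{Short disjoint paths.} We use Theorem~\ref{thm:flow} only through the next lemma.

\begin{lemma}[Proof in Appendix~\ref{app}]\label{lem:paths}
Let $F$ have nonnegative vertex lengths, and let $t\notin A$, $\beta>0$ and $\delta\le1$. Let $\mu$ be the maximum value of a fractional packing of $(A,t)$-paths of length at most $\beta$, with load at most $1$ on each vertex other than $t$. In $\hO(|F|)$ work and $\hO(1)$ depth one can find at least $\delta\mu/16$ $(A,t)$-paths of length at most $(1+\delta)\beta$. They are disjoint except at $t$, and each meets $A$ only in its first vertex.
\end{lemma}

\section{A Framework for Parallel Vertex Connectivity}

\begin{theorem}\label{thm:main}
There is a randomized {\sf PRAM} algorithm that takes a simple undirected graph $G=(V,E)$ and an integer $k\ge1$, and has the following guarantees.
\begin{itemize}
\item \emph{(Correctness)} If $\kappa<k$, it returns a minimum vertex cut w.h.p. If $\kappa\ge k$, it always returns $\bot$.
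\item \emph{(Complexity)} It takes $\hO(m+nk^{\omega-1})$ work and $\hO(1)$ depth.
\end{itemize}
\end{theorem}

\subsection{Algorithmic Components}

Each of the following five procedures has depth $\hO(1)$.

\begin{lemma}[Enclosure]\label{lem:enc}
Given disjoint nonadjacent sets $A\ne\emptyset$ and $B$ in a graph $F$, the procedure $\alg{Enclose}(F,A,B)$ takes $\hO(|F|)$ work. It returns $U\supseteq A$ with $N[U]\cap B=\emptyset$ and $|N(U)|\le1.1\lambda(A,B)$. The set $U$ contains
\begin{enumerate}
\item every set $X$ attaining the minimum in $\lambda(A,B)$, and
\item every extreme set $L$ with $L\cap A\ne\emptyset$ and $N[L]\cap B=\emptyset$.
\end{enumerate}
\end{lemma}

By convention, $\alg{Enclose}(F,\emptyset,B)=\emptyset$.

\begin{lemma}[Isolation]\label{lem:iso}
Given an independent set $T$ in $F$, one can compute sets $(U_s)_{s\in T}$ in $\hO(|F|)$ work. Each $U_s$ is empty or contains $s$, and each vertex lies in $\hO(1)$ of the sets. Every connected extreme set $L$ with $s\in L$ and $N[L]\cap T=\{s\}$ is contained in $U_s$.
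\end{lemma}

\begin{lemma}[Exact $(s,t)$-cuts]\label{lem:st}
Given nonadjacent $s,t$ in $F$ and an integer $k$, let $n_0=|V(F)\setminus N[t]|$. In $\hO(|F|+n_0k^{\omega-1})$ work one can return an $(s,t)$-separator or $\bot$. If $\lambda(s,t)<k$, the output is a minimum separator.
\end{lemma}

The last two components adapt ideas of \cite{BJMY} and are proved in Appendix~\ref{app}. The \emph{spread} of a vertex set is the maximum of $|N[u]\triangle N[v]|$ over its pairs of vertices.

\begin{lemma}[Clustering]\label{lem:clu}
Given $\ell\ge1$, one can partition $V$ in $\tO(m+n)$ work into clusters of spread at most $d=\Theta(\ell\log^3n)$. Any fixed set of spread at most $2\ell$ lies in one cluster with probability at least $1/3$.
\end{lemma}

\begin{lemma}[Small clusters]\label{lem:small}
Let $C$ have spread at most $d$, and let $T\subseteq C$ satisfy $|T|d=\tO(|C|)$. Put $\kappa_C(s)=\min\{|N(X)|:s\in X\subseteq C\}$. Suppose $\kappa_C(s)\ge|N[s]|-d$ for some $s\in T$. Then the values $\kappa_C(s)$ for all $s\in T$ can be computed in $\hO(\vol(C)+|C|^\omega)$ work.
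\end{lemma}

\subsection{Main Algorithm and Analysis (Proof of Theorem~\ref{thm:main})}

\paragraph{Algorithm.} If $G$ is disconnected, return $\emptyset$. If $n<4k$, use Theorem~\ref{thm:dense} and verify its output. Assume neither holds.

For $s\in U\subseteq V$, define $\alg{Solve}(s,U)$ as follows. Take the graph on $N[U]$ formed by the edges with an end in $U$. Join a new vertex $t$ to $N(U)$ and apply Lemma~\ref{lem:st}. This costs $\hO(\vol(U)+|U|k^{\omega-1})$ work.

For each power of two $\ell\le2n$, run $\Theta(\log^4n)$ independent trials of the following steps, with $d$ as in Lemma~\ref{lem:clu}.
\begin{description}
\item[Step 1.] Choose $t_0\in V$ uniformly and put $V_0=V\setminus N[t_0]$.
\item[Step 2.] If $\ell\ge k$, the only \emph{candidate set} is $V_0$. Otherwise, compute the clusters of Lemma~\ref{lem:clu} and restrict them to $V_0$. In each cluster $C$ with $|C|\ge8k$, choose $t_C$ uniformly and make $C\setminus N[t_C]$ a candidate set.
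\item[Step 3.] In each candidate set $V'$, sample each vertex with probability $1/(4d)$. Let $T$ consist of the sampled vertices with no sampled neighbor in $V'$. Apply Lemma~\ref{lem:iso} to $G[V']$ and $T$. Call $\alg{Solve}(s,U_s)$ for each nonempty $U_s$.
\item[Step 4.] If $\ell<k$, consider each cluster $C$ with $\ell/2\le|C|<8k$. Draw $\lceil2|C|/\ell\rceil$ vertices of $C$ independently and apply Lemma~\ref{lem:small} to them. Call $\alg{Solve}(s,C)$ for one with the least computed value.
\end{description}
Return the smallest separator found if its size is less than $k$. Otherwise return $\bot$.

\paragraph{Correctness.} Every set passed to $\alg{Solve}$ lies in $V_0$. Hence every separator found separates its vertex $s$ from $t_0$ in $G$. This settles the case $\kappa\ge k$.

Suppose $\kappa<k$. Let $S$ be a minimum vertex cut and $L$ a smallest component of $G-S$. Then $L$ is connected and extreme, and $N(L)=S$. It suffices that some call $\alg{Solve}(s,U)$ has $s\in L\subseteq U$.

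Consider a trial with $|L|\le\ell<2|L|$. At least $(n-k)/2\ge3n/8$ vertices lie outside $N[L]$, so $L\subseteq V_0$ with probability at least $3/8$. Every $u\in L$ has $N[u]\subseteq N[L]$ and degree at least $\kappa$. Therefore
\begin{equation}\label{eq:close}
|N[L]\setminus N[u]|\le\ell ,
\end{equation}
and $L$ has spread at most $2\ell$. If $\ell<k$, then $L$ lies in one cluster $C$ with constant probability. Condition on these events.

First suppose $\ell<k$ and $|C|<8k$. Step 4 draws a vertex $s\in L$ with constant probability. For this vertex $\kappa_C(s)=\kappa\ge|N[s]|-\ell$, so Lemma~\ref{lem:small} applies. The selected vertex then has value $\kappa$, and its call to $\alg{Solve}$ returns a minimum cut.

In the other cases, with constant probability some candidate set $V'$ contains $L$ and satisfies $|N[L]\cap V'|\le2d$. For $\ell\ge k$ this holds because $|N[L]|\le2\ell$. For $\ell<k$ and $|C|\ge8k$, we have $t_C\notin N[L]$ with probability at least $3/4$. Then $L$ avoids $N[t_C]$, and \eqref{eq:close} gives $|N[L]\setminus N[t_C]|\le\ell+d$.

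With probability at least $|L|/(8d)=\Omega(\log^{-3}n)$, Step 3 samples exactly one vertex $s$ of $N[L]\cap V'$, and $s\in L$. Since $L$ is extreme in $G[V']$, Lemma~\ref{lem:iso} then gives $L\subseteq U_s$. So some trial succeeds w.h.p.

\paragraph{Complexity.} The candidate sets of a trial are disjoint, so each vertex lies in $\hO(1)$ sets $U_s$. Step 3 thus takes $\hO(m+nk^{\omega-1})$ work. So does Step 4, since $\sum_C|C|^\omega\le n(8k)^{\omega-1}$. All trials and all sets are handled in parallel. We abort any call that exceeds its stated bounds. \qed

\section{Enclosing Minimum Cuts (Proof of Lemma~\ref{lem:enc})}

Fix a graph $F$ and a vertex $t$. A \emph{region} is a vertex set containing $t$. Vertices may carry any number of \emph{markers}, all of the same weight $\rho\in[1/\polylog(n),1]$. Let $\mk(X)$ count the markers on $X$. Define the \emph{energy} $\mathcal E(C)=|N(C)|+\rho\,\mk(C)$. For regions $D\subseteq C$ and $\gamma\ge0$, define the \emph{gain}
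\begin{align*}
g_\gamma(C,D)&=\mathcal E(C)-\mathcal E(D)-\gamma|N(D)\cap C|\\
&=|N(C)\setminus N(D)|+\rho\,\mk(C\setminus D)-(1+\gamma)|N(D)\cap C|.
\end{align*}
Put $\Delta_\gamma(C)=\max_Dg_\gamma(C,D)\ge0$. For regions $D'\subseteq D\subseteq C$ we have $N(D')\cap C\subseteq(N(D')\cap D)\cup(N(D)\cap C)$. Thus $g_\gamma(C,D')\ge g_\gamma(C,D)+g_\gamma(D,D')$, and
\begin{equation}\label{eq:drop}
\Delta_\gamma(D)\le\Delta_\gamma(C)-g_\gamma(C,D).
\end{equation}
Let $\nu=\vol(C)+\mk(C)$ for the input region $C$. The procedures in the next three lemmas take $\hO(\nu)$ work and $\hO(1)$ depth.

\subsection{Fair Regions}

\begin{lemma}[Proof in Section~\ref{sec:imp}]\label{lem:imp}
Given $C$, $\gamma\in[0,1/2]$ and an accuracy $\eta\le1/2$, one can find a region $D\subseteq C$ with the following property. If $\Delta_{\gamma+\eta}(C)>0$, then
\[g_\gamma(C,D)\ge\tfrac\eta{10}\max\{\Delta_{\gamma+\eta}(C),\rho\}.\]
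\end{lemma}

\begin{lemma}\label{lem:fair}
Given $C$ and an accuracy $\eps\le1/2$, one can find a region $C'\subseteq C$ with $|N(C')|\le|N(C)|+\rho\,\mk(C)$ such that every region $D\subseteq C'$ satisfies
\begin{equation}\label{eq:fair}
|N(C')\setminus N(D)|+\rho\,\mk(C'\setminus D)\le(1+\eps)|N(D)\cap C'|.
\end{equation}
\end{lemma}
\begin{proof}
Put $H=\lceil\log_2(\nu/\rho)\rceil+1$ and $\eta=\eps/H$. Run stages $a=0,\dots,H-1$. We maintain $\Delta_{a\eta}(C)\le2^{-a}\nu$ at the start of stage $a$. This holds for $a=0$ since $\mathcal E(C)\le\nu$.

In stage $a$, call Lemma~\ref{lem:imp} with $\gamma=a\eta$. If the gain is at least $\frac\eta{10}\max\{2^{-a-1}\nu,\rho\}$, replace $C$ by $D$ and repeat. Otherwise end the stage. By \eqref{eq:drop}, a stage makes at most $20/\eta$ replacements. Its last call certifies $\Delta_{(a+1)\eta}(C)\le2^{-a-1}\nu$.

The last call of the last stage has gain below $\eta\rho/10$. So it certifies $\Delta_\eps(C)=0$, which is \eqref{eq:fair}. The energy never increases, which gives the bound on $|N(C')|$.
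\end{proof}

\subsection{Advancing Past an Unknown Cut}

From now on $\eps=\log^{-8}n$. The next lemma tolerates a small error in Lemma~\ref{lem:tight}, which we need in Section~\ref{sec:st}.

\begin{lemma}\label{lem:adv}
Given a region $C$, one can find a region $C'\subseteq C$ with $|N(C')|\le(1+\log^{-3}n)|N(C)|$ and the following property. Let $(L,S,R)$ be any partition with $t\in R$ and no edge between $L$ and $R$, and put $j=|S\cap C|$. If
\begin{equation}\label{eq:hyp}
|N(D)\cap L|\ge|S\cap D|-\eps j\qquad\text{for all regions }D\subseteq C,
\end{equation}
then $|S\cap C'|\le(1-\Omega(1/\log n))\,j$.
\end{lemma}
\begin{proof}
Let $\rho=\log^{-6}n$.

\emph{Step 1 (route the boundary).} Apply Lemma~\ref{lem:fair} without markers to get $C_1$. Let $Z\subseteq N(C_1)$, and suppose a set $Q\not\ni t$ meets every path from $Z$ through $C_1$ to $t$. Apply \eqref{eq:fair} to the component of $t$ in $F[C_1]-Q$. This gives $|Z\setminus Q|\le2|Q\cap C_1|$, so $|Q|\ge|Z|/2$. By Menger's theorem there are at least $|Z|/2$ such paths, disjoint except at $t$.

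Hence Lemma~\ref{lem:paths} with zero lengths routes a constant fraction of any such $Z$. Repeat it on the unrouted vertices. After $c=O(\log n)$ calls, every vertex of $N(C_1)$ has a path through $C_1$ to $t$. Each vertex other than $t$ is on at most $c$ of these paths. The paths now stay fixed.

\emph{Step 2 (binary search).} Start from $C'=C_1$ and run rounds $i=\lceil\log_2\nu\rceil,\dots,1,0$. In round $i$, consider every path $(v_0,v_1,\dots)$ and every index $a$ with $v_a\notin C'$ and $v_{a+1}\in C'$. Put a marker on $v_{a+2^i}$ if this vertex exists and lies in $C'$. Update $C'$ by Lemma~\ref{lem:fair}, and then erase the markers.

Each such $v_a$ lies in $N(C')$, so a round places at most $c|N(C')|$ markers. In total the boundary grows by a factor $(1+\rho c)^{O(\log n)}\le1+\log^{-3}n$.

\emph{Progress.} If $|S\cap C_1|\le j/2$, we are done. Otherwise, by \eqref{eq:hyp}, at least $j/3$ of the paths start in $L$. On such a path let $v_p$ be the first vertex of $S$. It lies in $C_1$, and all earlier vertices lie in $L$. Define the \emph{gap} of the path as $p-\max\{a\le p:v_a\notin C'\}$. Gaps never increase, and a gap is zero exactly when $v_p\notin C'$.

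Suppose a gap lies in $[2^i,2^{i+1})$ before round $i$. Then the maximizing index $a$ places a marker on $v_{a+2^i}\in L\cup S$. If that vertex leaves $C'$, the gap falls below $2^i$. Otherwise we call the path \emph{lost}.

Let $u$ be the number of markers on $C'\cap(L\cup S)$ after the update. Apply \eqref{eq:fair} with $D=C'\cap R$. No vertex of $L$ is in $N(D)$, and $N(D)\cap C'\subseteq S$. So
\[|N(C')\cap L|+\rho u\le(1+\eps)|S\cap C'|.\]
By \eqref{eq:hyp} for the region $C'$, we get $u\le2\eps j/\rho$. Over all rounds, $O(\eps j\log n/\rho)\le j/6$ paths are lost. The other paths, at least $j/6$ of them, end with gap zero. So at least $j/(6c)$ vertices of $S$ have left the region.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:enc}]
Contract $A$ to $s$ and $B$ to $t$. If $B=\emptyset$, let $t$ be a new isolated vertex. Write $\lambda=\lambda(s,t)$, and let $(L,S,R)$ be any minimum $(s,t)$-cut.

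We first find a separator $Z$ of size at most $1.02\lambda$, starting from $Z=N(s)$. Let $C_s$ and $C_t$ denote the components of $s$ and $t$ in $F-Z$, for the current $Z$. Replace $Z$ by $N(C_t)$ and then by $N(C_s)$. Now $Z=N(C_s)=N(C_t)$. Take $\eta=1/100$ and no markers. With $s$ in the role of $t$ in the second term,
\[g_\eta(C_t,C_t\cap R)+g_\eta(C_s,C_s\cap L)\ge|Z\setminus S|-(1+\eta)|S\setminus Z|\ge|Z|-1.01\lambda .\]
Apply Lemma~\ref{lem:imp} with $\gamma=0$ on both sides, and keep the smallest separator seen. If $|Z|>1.02\lambda$, one of the two sets $N(D)$ is a separator smaller than $Z$ by a constant factor. So $O(\log n)$ repetitions suffice.

Starting from $C=C_t$, apply Lemma~\ref{lem:adv} $\Theta(\log^2n)$ times. The boundary stays at most $1.1\lambda$. Lemma~\ref{lem:tight} gives \eqref{eq:hyp} each time, so at the end $S\cap C=\emptyset$. Replace $C$ by the component of $t$ in $F[C]$, which lies in $R$. Return $U=V(F)\setminus N[C]$. Then $L\subseteq U$ and $N(U)\subseteq N(C)$. The minimum cut was arbitrary, so item 1 holds.

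For item 2, let $X$ attain $\lambda(A,B)$ and let $L$ now be the given extreme set. Since $X\cap L\neq\emptyset$,
\[|N(X\cup L)|\le|N(X)|+|N(L)|-|N(X\cap L)|\le|N(X)|.\]
So $X\cup L$ also attains $\lambda(A,B)$, and item 1 applies.
\end{proof}

\subsection{Deferred Proof of Lemma~\ref{lem:imp}}\label{sec:imp}

Let $I=C\setminus\{t\}$. Form a set $Z$ of \emph{sources} as follows. Each $z\in N(C)$ is a source with supply $b_z=1$. For each marker on $C$, attach a new pendant source with supply $\rho$ to the marked vertex. A \emph{route} is a path from a source to $t$ whose other vertices all lie in $C$.

For a region $D\subseteq C$, let $Z_D$ be the set of sources with no neighbor in $D$, and let $S_D=N(D)\cap C$. Then
\[g_\gamma(C,D)=b(Z_D)-(1+\gamma)|S_D|,\]
and every route from $Z_D$ meets $S_D$. Put $\theta=\eta/20$ and $\xi=1/(r\nu)$. Errors of order $\xi\nu=1/r$ are smaller than every inverse polylogarithm.

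\begin{claim}\label{cl:step}
Given $x\in[\xi,1]^{Z\cup I}$, one can find a region $D\subseteq C$ and a nonnegative combination of routes, with loads $f_i=O(\log n/\theta)$ for $i\in Z\cup I$, such that
\[g_\gamma(C,D)\ge\langle x,a\rangle-O(1/r).\]
Here $a_z=(1-4\theta)b_z-f_z$ for $z\in Z$, and $a_v=f_v-(1+\gamma)$ for $v\in I$. This takes $\hO(\nu)$ work and $\hO(1)$ depth.
\end{claim}
\begin{proof}
For a route $P$ from $z$, write $\pi(P)=x_z$ and $\ell(P)=x(P\cap I)$. We build $y\in\mathbb R_{\ge0}^{Z\cup I}$ and a multiset $\mathcal P$ of routes such that
\begin{enumerate}
\item[(a)] every route $P$ has $\ell(P)+y(P)\ge(1-3\theta)\pi(P)$;
\item[(b)] every $P\in\mathcal P$ has $\ell(P)\le(1-\theta)\pi(P)$;
\item[(c)] $\|y\|_1\le1/r+\sum_{P\in\mathcal P}\pi(P)$;
\item[(d)] each vertex other than $t$ lies on $O(\log n)$ routes of $\mathcal P$.
\end{enumerate}
Start with $y\equiv\xi$. The only operation is to \emph{accept} a route with $\ell(P)+y(P)\le(1-\theta)\pi(P)$, which adds it to $\mathcal P$ and doubles $y$ on it. Properties (b) and (c) follow at once. Property (d) holds because a coordinate of $y$ is doubled only while it is at most $1$.

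To obtain (a), divide the sources into $O(\log n/\theta)$ classes of the form $x_z\in[p,(1+\theta)p)$. Treat the classes one after another, with the other sources deleted. Put
\[H=\lceil\log_2\nu\rceil+1,\qquad\delta=\theta/H,\qquad\beta_i=(1-\theta)p(1+\delta)^{-i}.\]
Let $\mu_i$ be the maximum fractional packing of routes from the class whose $(\ell+y)$-length is at most $\beta_i$. It can only decrease over time.

Phase $i=0,\dots,H-1$ starts with $\mu_i\le2^{-i}\nu$. Call Lemma~\ref{lem:paths} with bound $\beta_{i+1}$ and accuracy $\delta$. If it returns fewer than $\delta2^{-i-1}\nu/16$ routes, then $\mu_{i+1}\le2^{-i-1}\nu$ and the phase ends. Otherwise accept all the routes and repeat.

Every route accepted in the phase had length at most $\beta_i$ when the phase began. By (d), there are therefore $O(2^{-i}\nu\log n)$ of them, so the phase makes $O(\log n/\delta)$ calls. At the end $\mu_H<1$, so every route from the class is longer than $\beta_H\ge(1-\theta)^2p$. This proves (a).

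Give each route of $\mathcal P$ weight $2/\theta$, and let $f$ be the resulting loads. By (b) and (c),
\begin{equation}\label{eq:profit}
\sum_{z\in Z}x_zf_z-\sum_{v\in I}x_vf_v=\frac2\theta\sum_{P\in\mathcal P}(\pi(P)-\ell(P))\ge2\|y\|_1-2/r.
\end{equation}

It remains to find $D$. Let $w_v$ be $x_v+y_v$ rounded up to a multiple of $\xi$, and let $w_t=0$. Give each edge $uv$ of $F[C]$ length $(w_u+w_v)/2$. Compute $\phi$ by Theorem~\ref{thm:pot} with accuracy $\theta$, setting $\phi=\infty$ outside the component of $t$. Put $\psi(v)=\phi(v)+w_v/2$. Then $\psi(v)\le\psi(u)+w_v$ on every edge $uv$. Also, $\psi(v)$ is at least $1-\theta$ times the least $w$-length of a $(v,t)$-path in $F[C]$.

Choose $\tau\in(0,1)$ uniformly and let $D=\{v\in C:\psi(v)<\tau\}$. A vertex $v$ is in $S_D$ only if $\psi(v)-w_v<\tau\le\psi(v)$, which has probability at most $w_v$. By (a), every neighbor $v\in C$ of a source $z$ has $\psi(v)\ge(1-4\theta)x_z-y_z$. So $z\in Z_D$ with at least this probability. Therefore
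\[\mathbb E[g_\gamma(C,D)]\ge(1-4\theta)\sum_zb_zx_z-(1+\gamma)x(I)-2\|y\|_1-O(1/r).\]
By \eqref{eq:profit}, this is at least $\langle x,a\rangle-O(1/r)$. Each source and each vertex contributes to the gain on an interval of thresholds. So sorting and prefix sums find the best $\tau$.
\end{proof}

\paragraph{Algorithm.} Let $W=O(\log n/\theta)$ bound all $|a_i|$, with $W\ge1$, and put $\sigma=\eta\rho/(40W^2)$. Start with $x\equiv\xi$. In each of $\Theta(\log n/(\sigma\eta\rho))$ rounds, apply Claim~\ref{cl:step}. Then replace each $x_i$ by $x_i(1+\sigma a_i)$, clipped to $[\xi,1]$. Return the region of largest gain. There are $\tO(1)$ rounds, so the complexity is as claimed.

\paragraph{Correctness.} Let $D^*$ attain $\Delta_{\gamma+\eta}(C)>0$. Put $b^*=b(Z_{D^*})$ and $J=Z_{D^*}\cup S_{D^*}$. Then
\[b^*\ge\max\{\Delta_{\gamma+\eta}(C),\rho\},\qquad(1+\gamma)|S_{D^*}|\le(1-\eta/2)b^*,\qquad|J|\le2b^*/\rho .\]
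Every route from $Z_{D^*}$ meets $S_{D^*}$, so $f(S_{D^*})\ge f(Z_{D^*})$. Thus in every round
\[a(J)\ge(1-4\theta)b^*-(1+\gamma)|S_{D^*}|\ge\eta b^*/4 .\]

Suppose all gains found are below $\eta b^*/10$. Consider $\Phi=\sum_ix_i-\sum_{i\in J}\ln x_i\ge0$, which starts at $O(b^*\log n/\rho)$. Clipping down to $1$ does not increase $\Phi$, and clipping up to $\xi$ adds at most $1/r$. Since $-\ln(1+u)\le-u+u^2$ for $|u|\le1/2$, one round changes $\Phi$ by at most
\[\sigma\langle x,a\rangle-\sigma a(J)+\sigma^2W^2|J|+1/r\le\sigma\eta b^*\left(\tfrac1{10}-\tfrac14+\tfrac1{20}\right)+O(1/r)\le-\sigma\eta b^*/20 .\]
So $\Phi$ becomes negative before the last round, a contradiction. \qed

\section{Isolating the Terminals (Proof of Lemma~\ref{lem:iso})}

\paragraph{Algorithm.} If $T=\emptyset$, stop. If $T=\{s\}$, return $U_s=V(F)$. Otherwise split $T$ evenly into groups $T_1,\dots,T_r$, some possibly empty. Put $A_i=T_i$, $W_i=\emptyset$ and $H=F$. We write $B_i=\bigcup_{j\ne i}A_j$ for the current groups. Run $\Theta(\log n)$ rounds of the following steps.
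\begin{description}
\item[Step 1.] Compute $X_i=\alg{Enclose}(H,A_i,B_i)$ for all $i$.
\item[Step 2.] Let $Q$ be the set of vertices lying in at least three sets $X_i$. Add $X_i\setminus Q$ to $W_i$.
\item[Step 3.] Let $H'=H[\bigcup_iX_i]$ and $Y_i=\alg{Enclose}(H',X_i\cap Q,B_i)$. Replace each $A_i$ by $A_i\cap Y_i$, and replace $H$ by $H'$.
\end{description}
Then recurse on each pair $(F[W_i],T_i\cap W_i)$. A terminal $s\in T_i\setminus W_i$ receives $U_s=\emptyset$.

\begin{claim}\label{cl:third}
Each round reduces $\Lambda=\sum_i\lambda_H(A_i,B_i)$ by a factor of at least $3$.
\end{claim}
\begin{proof}
In $H$, let $P_i=X_i\setminus\bigcup_{j\ne i}N[X_j]$. It contains $A_i$, and $N[P_i]$ avoids $B_i$. So $\sum_i|N(P_i)|\ge\Lambda$, while $\sum_i|N(X_i)|\le1.1\Lambda$.

For a vertex $v$, let $x_v$, $y_v$ and $p_v$ count the indices $i$ with $v\in X_i$, $v\in N(X_i)$ and $v\in N(P_i)$, respectively. Then $\sum_v(y_v-p_v)\le\Lambda/10$. If $v\in N(P_i)$, then $v\in N[X_i]\setminus P_i$, and $v$ lies in no $X_j$ with $j\ne i$. Consequently
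\[p_v\le y_v\ \text{ if }x_v=0,\qquad p_v\le\min\{1,y_v\}\ \text{ if }x_v=1,\qquad p_v=0\ \text{ if }x_v\ge2 .\]
In particular, $y_v-p_v\ge0$ for every $v$.

Let $e_v$ count the indices $i$ with $v\in N_{H'}(X_i\cap Q)$, and suppose $e_v>0$. Then $x_v\ge1$ since $v$ is in $H'$. Also $x_v+y_v\ge3$, since $v$ has a neighbor in $Q$. There are three cases.
\begin{itemize}
\item If $x_v=1$, then $y_v\ge2$ and $e_v\le1+y_v\le3(y_v-1)$.
\item If $x_v=2$, then $y_v\ge1$ and $e_v\le2+y_v\le3y_v$.
\item If $x_v\ge3$, then $v\in Q$. Only indices with $v\notin X_i$ count, so $e_v\le y_v$.
\end{itemize}
In each case $e_v\le3(y_v-p_v)$. Hence $\sum_i|N_{H'}(X_i\cap Q)|\le0.3\Lambda$, and so $\sum_i|N_{H'}(Y_i)|\le0.33\Lambda$. Each $Y_i$ contains the new $A_i$, and $N_{H'}[Y_i]$ avoids the new $B_i$. So this sum bounds the new value of $\Lambda$.
\end{proof}

\paragraph{Correctness.} Let $L$ and $s$ be as in the lemma, with $s\in T_i$. Suppose $s\in A_i$ and $L\subseteq V(H)$ at the start of a round. Then $L$ is extreme in $H$, so $L\subseteq X_i$ by Lemma~\ref{lem:enc}. If $L$ avoids $Q$, then $L\subseteq W_i$. Otherwise $L$ meets $X_i\cap Q$ and is extreme in $H'$. Then $L\subseteq Y_i$, and the supposition holds in the next round too.

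By Claim~\ref{cl:third}, some round starts with $\Lambda=0$. In that round every $X_j$ is a union of components of $H$. Since $L$ is connected and $s\notin X_j$ for $j\ne i$, the set $L$ avoids $Q$. So $L\subseteq W_i$ in the end. It satisfies the hypotheses of the lemma in $F[W_i]$, and induction finishes the proof.

\paragraph{Complexity.} A round adds a vertex to at most two sets $W_i$, and the recursion has $O(\sqrt{\log n})$ levels. So each vertex and each edge occurs in $(\log n)^{O(\sqrt{\log n})}=\hO(1)$ instances. An instance makes $O(r\log n)=\hO(1)$ calls to $\alg{Enclose}$. \qed

\section{Finding Exact $(s,t)$-Cuts (Proof of Lemma~\ref{lem:st})}\label{sec:st}

\paragraph{Preprocessing.} Common neighbors of $s$ and $t$ lie in every separator. Delete them now and add them to the output at the end. Then $\lambda=\lambda(s,t)\le\deg s<n_0$.

Compute $U=\alg{Enclose}(F,\{s\},\{t\})$, and return $\bot$ if $|N(U)|\ge1.1k$. Otherwise contract $V(F)\setminus N[U]$ into $t$. Then do the same with $s$ and $t$ exchanged. These contractions preserve $\lambda$, and every separator of the new graph separates the old one. We may thus assume that $F$ has $n'=O(n_0)$ vertices and that $s$ and $t$ have degree $O(k)$. Fix a minimum $(s,t)$-cut $(L,S,R)$ for the analysis.

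\subsection{Splitting or Discarding}

Let $h$ be as in Theorem~\ref{thm:krv}, and put $\zeta=1/(10^4h)$.

\begin{lemma}\label{lem:split}
Let $K\subseteq K_0$ with $s,t\notin N[K_0]$, and put $b=\max\{1,|N(K_0)|\}$. In $\hO(\vol(K_0))$ work and $\hO(1)$ depth one can partition $K$ into $Z,K_1,K_2$, with no edge between $K_1$ and $K_2$, such that
\begin{itemize}
\item $|Z|=\tO(b)$ and $|K_1|\le(1-\zeta)|K|$;
\item either $|K_2|\le(1-\zeta)|K|$, or $K_2$ is labeled \emph{discarded} and is contained in $L$ or in $R$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $q=b\log^{20}n$, taken even. If $|K|\le2q$, return $Z=K$.

Call a set \emph{heavy} if it contains more than $(1-\zeta)|K|$ vertices of $K$. Call $Z'$ a \emph{splitter} if $F[K_0]-Z'$ has no heavy component. If we ever find a splitter $Z'$ of size $\tO(b)$, we stop and return $Z=Z'\cap K$. The components of $F[K\setminus Z]$ can then be grouped into two sets of size at most $(1-\zeta)|K|$.

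Unless $\emptyset$ is a splitter, let $C$ be the heavy component of $F[K_0]$. We run $\Theta(\log^2n)$ rounds, keeping $C$ connected and heavy with $|N(C)|\le2b$.

\begin{description}
\item[Step 1 (tokens).] Choose a uniform set of $q$ \emph{tokens} from $C\cap K$.

\item[Step 2 (game).] Play the game of Theorem~\ref{thm:krv} on the tokens. For each bisection, call Lemma~\ref{lem:paths} $\log^5n$ times with zero lengths. Each call joins still unmatched tokens of the two halves by disjoint paths in $F[C]$, using a new sink adjacent to the unmatched tokens of one half.

If at most $100\zeta q$ tokens per half remain unmatched, complete the matching by arbitrary \emph{fake} edges. Otherwise take a call that found at most $q/\log^5n$ paths. By Menger's theorem, the two sets unmatched before that call can be separated in $F[C]$ by deleting $O(q/\log^5n)$ vertices, possibly including tokens. Find such a set $Z''$ with $\alg{Enclose}$, and stop with the splitter $Z''\cup N(C)$.

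\item[Step 3 (sinks).] Call a token \emph{good} if the walk from it crosses a fake edge with probability at most $1/10$. One backward pass over the matchings computes these probabilities. Choose a uniform set of $b\log^2n$ good tokens as \emph{sinks}, and join them to a new vertex $t'$.

\item[Step 4 (advance).] Apply Lemma~\ref{lem:adv} to $C\cup\{t'\}$, with $t'$ in the role of $t$. Call the result $C'\cup\{t'\}$. If $N_F(C')$ is a splitter, stop. Otherwise replace $C$ by the heavy component of $F[K_0]-N_F(C')$.
\end{description}
After the last round, return $Z=N(C)\cap K$, the discarded set $K_2=C\cap K$, and $K_1=K\setminus N[C]$. There are $\tO(1)$ calls on graphs of size $O(\vol(K_0))$, which gives the complexity.

\emph{A sampling bound.} We use a union bound over separators, in the spirit of \cite{FM}. Suppose a fixed set is expected to contain at most $\mu$ elements of a uniform sample. By the Chernoff bound, it contains more than $2\mu+x$ with probability at most $e^{-x/2}$. There are $n^{O(z)}$ vertex sets of size $z$. So w.h.p., for every $Z'$ that is not a splitter,
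\begin{equation}\label{eq:sample}
\text{the heavy component of $F[K_0]-Z'$ misses at most }4\zeta q+O((|Z'|+1)\log n)\text{ tokens.}
\end{equation}

\emph{Step 2 stops correctly.} A heavy component left by $Z''\cup N(C)$ would meet $C$, and so would lie in $C\setminus Z''$. It would then miss one of the two separated sets entirely, hence more than $100\zeta q$ tokens. This contradicts \eqref{eq:sample}.

\emph{The invariant.} Start one walk at each token. Each matching edge is crossed by one walk in expectation, and there are at most $100\zeta qh=q/100$ fake edges. So at least $0.9q$ tokens are good.

By \eqref{eq:sample} and the same union bound for the sinks, w.h.p.\ every heavy component left by a set of at most $2b$ vertices contains half of the sinks. Over all rounds, Lemma~\ref{lem:adv} enlarges the boundary by a factor less than $2$. So $|N(C'\cup\{t'\})|\le2b$. This boundary includes every sink outside $C'$. The new heavy component thus contains a sink in $C'$, so it is a component of $F[C']$. The invariant follows, and $C$ only shrinks.

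\emph{Progress.} Let $Y\in\{L,R\}$ satisfy $|Y\cap K|\le|K|/2$, and put $j=|S\cap C|$. W.h.p.\ at most $0.6q$ tokens lie in $Y$, so every walk ends outside $Y$ with probability at least $0.2$. A walk from a good token in $Y$ therefore crosses a real edge leaving $Y$ with probability at least $0.1$. The path of such an edge meets $S\cap C$, so there are at most $jh\log^5n$ such edges. Hence $Y$ contains at most $10jh\log^5n$ good tokens.

Let $X$ be the set of sinks in $Y$. Then $\mathbb E|X|=O(j\log^{-11}n)$, so $|X|\le\eps j/2$ with probability at least $1/2$. In that event, consider the partition with $L'=Y\setminus X$ and $S'=S\cup X$, whose third part holds all other vertices, including $t'$. Lemma~\ref{lem:tight} applies to both sides of the cut, because $s,t\notin N[K_0]$. So every region $D\subseteq C\cup\{t'\}$ satisfies
\[|N(D)\cap L'|\ge|S\cap D|-|X|\ge|S'\cap D|-\eps j .\]
By Lemma~\ref{lem:adv}, the new value of $j$ is at most $(1-\Omega(1/\log n))(1+\eps)j=(1-\Omega(1/\log n))j$.

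The value $j$ never increases, so w.h.p.\ it is zero after the last round. Then the connected set $C$ lies in $L$ or in $R$.
\end{proof}

\subsection{A Decomposition of Width $\hO(k)$}

We build a binary tree of \emph{pieces}. The root is $V(F)\setminus(N[s]\cup N[t])$, which has $O(k)$ neighbors. Every piece $K$ has an ancestor $K_0$ as its \emph{anchor}, and the root is its own anchor.

If $|K|\le k$, then $K$ is a leaf with separator $Z_K=K$. Otherwise apply Lemma~\ref{lem:split} to $K$ and $K_0$. Put $Z_K=Z$, and take as children the nonempty parts that are not discarded. A child inherits the anchor $K_0$ if it has more than $|K_0|/r$ vertices. Otherwise it becomes its own anchor.

\paragraph{Width.} The tree has height $O(\log n/\zeta)=\tO(1)$. Let $K$ have anchor $K_0$, with $b$ as in Lemma~\ref{lem:split}. The neighbors of $K$, and of its two parts, lie in $N(K_0)$ or in the separators on the tree path from $K_0$ to $K$. So there are $\tO(b)$ of them.

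The bound on the boundary thus grows by a factor $\tO(1)$ only when the anchor changes. This happens $O(\sqrt{\log n})$ times on any path from the root. So all separators, and all neighborhoods of pieces and of discarded sets, have size $\hO(k)$.

\paragraph{Complexity.} An anchor serves at most $r$ pieces on each level, and a vertex lies in $O(\sqrt{\log n})$ anchors. So the construction takes $\hO(|F|)$ work and $\hO(1)$ depth. The pieces on one level are disjoint, and only pieces larger than $k$ are split. Hence there are $\tO(1+n'/k)$ pieces.

\paragraph{The reduced graph.} Delete each discarded set and make its neighborhood a clique. Call the result $F^\circ$. Distinct discarded sets are nonadjacent, so every $(s,t)$-path of $F$ shortcuts to one of $F^\circ$. Every separator of $F^\circ$ therefore separates $F$.

Conversely, each discarded set lies in $L$ or in $R$, so no new edge joins $L$ to $R$. Hence $S$ is a separator of $F^\circ$. It suffices to find a minimum separator of $F^\circ$.

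Let $K^\circ$ be the set of surviving vertices of a piece $K$. A discarded set with a neighbor in $K$ is contained in $K$. So all neighbors of $K^\circ$ in $F^\circ$ lie in $N_F(K)$.

\subsection{Reading Off the Cut}

In $F^\circ$, let $A=N(s)$, $B=N(t)$ and $V^\circ=V(F^\circ)\setminus\{s,t\}$. Let $M$ be the $V^\circ\times V^\circ$ matrix with an independent random entry at $(u,v)$ whenever $v\in N[u]$, and zeros elsewhere. Its diagonal is random, so any fixed principal submatrix is invertible w.h.p.

Let $M'=M[V^\circ\setminus B,V^\circ\setminus A]$. For a set $X$ of its rows, let $\Gamma(X)$ be the set of columns adjacent to $X$ in its pattern. Then
\[|N(X\cup\{s\})|=|A|+|\Gamma(X)|-|X| .\]
By the Dulmage--Mendelsohn decomposition, this is minimized by the set $X_0$ of rows that some maximum matching misses. So $N(X_0\cup\{s\})$ is a minimum separator.

W.h.p., a row is in $X_0$ exactly when deleting it preserves the rank of $M'$. This holds exactly when some vector in the left kernel is nonzero on that row. Hence a uniform vector $x$ of the left kernel has support $X_0$ w.h.p.

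We sample $x$ by nested dissection \cite{LRT}. For a piece $K$, write $Z=Z_K$ and $N=N_F(K)$, and define
\[T_K=M[N,K^\circ]\,M[K^\circ,K^\circ]^{-1}M[K^\circ,N].\]
Compute these matrices from the leaves upward. Form $M_K$ from $M[Z\cup N,Z\cup N]$ by zeroing the $N\times N$ block and then subtracting the children's matrices $T$. Their indices lie in $Z\cup N$. The block $M_K[Z,Z]$ is a Schur complement in $M[K^\circ,K^\circ]$, so it is invertible. Block elimination gives
\[T_K=M_K[N,Z]\,M_K[Z,Z]^{-1}M_K[Z,N]-M_K[N,N].\]
The root yields the Schur complement $\Sigma$ of $M$ onto $A\cup B$.

Extend $x$ by zeros on $B$. The kernel condition says that $xM$ vanishes outside $A$. Vanishing outside $A\cup B$ determines $x$ from $x|_{A\cup B}$, and then $(xM)|_{A\cup B}=x|_{A\cup B}\Sigma$. So choose $x|_{A\setminus B}$ uniformly in the left kernel of $\Sigma[A\setminus B,B\setminus A]$. Recover the other coordinates from the root downward by
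\[x|_Z=-x|_N\,M_K[N,Z]\,M_K[Z,Z]^{-1}.\]

There are $\tO(1+n'/k)$ operations on matrices of order $\hO(\min\{k,n'\})$, in $\tO(1)$ levels. They take $\hO(n'k^{\omega-1})$ work and $\hO(1)$ depth. The same bounds cover writing down the cliques. This proves Lemma~\ref{lem:st}. \qed

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Scale so that $\beta=1$, and put $e=\delta/6$. Delete the vertices longer than $1$. Round the other lengths up to multiples of $e/|F|$, which lengthens a path by at most $e$.

If $\mu>0$, then $\mu\ge1$. We try every power of two $q\le|F|$ and keep the largest output, so assume $\mu/2<q\le\mu$. Connect a new source to $A$ through a vertex and an edge of capacity $q$. Give $t$ capacity $q$, and give the other vertices of $F$ and all other edges capacity $1$. Use the lengths as costs.

Theorem~\ref{thm:flow} with budget $(1+e)q$ and accuracy $e$ gives a flow of value at least $(1-e)q$. Define its \emph{profit} as $1+\delta$ times its value, minus its cost. The profit is at least $\delta q/2$.

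We round the flow by Cohen's method \cite{Coh}. Split vertices into arcs, and add a return arc of cost $-(1+\delta)$ to obtain a circulation. Round all values down to multiples of $2^{-p}$, where $p=O(\log n)$. Restore conservation with arcs of cost $2$ to and from one extra node. For large enough $p$, this loses at most $\delta q/4$ profit.

For $i=p,\dots,1$, the arcs carrying an odd multiple of $2^{-i}$ form a subgraph with even degrees. Decompose it into closed trails. Push $2^{-i}$ around each trail in a direction that does not increase the cost. Each value stays between its original floor and ceiling, and the final circulation is integral.

Cut the circulation at the return arc and at the extra node, and decompose it into trails by pointer jumping. Only trails from the source to $t$ can have positive profit, and each has profit at most $2$. So at least $\delta q/8\ge\delta\mu/16$ of them have length below $1+\delta$. By the unit capacities, they are paths of $F$ that share only $t$. Keep the suffix of each from its last vertex in $A$.
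\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clu}]
For $i=1,\dots,H=\Theta(\log n)$, give the vertices independent random signs. Let $p_i(v)$ be the sum of the signs on $N[v]$. Put $w=\Theta(H\sqrt{\ell\log n})$ and $d=2w^2$. Cut each coordinate into intervals of length $w$, with a uniform random shift. The clusters are the cells of this grid.

Consider a fixed set of spread at most $2\ell$. By Hoeffding's inequality, w.h.p.\ each $p_i$ varies on it by $O(\sqrt{\ell\log n})\le w/(2H)$. The grid then splits the set with probability at most $1/2$.

Now let $D=|N[u]\triangle N[v]|>d$. The difference $p_i(u)-p_i(v)$ has second moment $D$ and fourth moment at most $3D^2$. By the Paley--Zygmund inequality, its absolute value exceeds $w$ with probability at least $1/12$. So w.h.p.\ some coordinate separates $u$ from $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Put $q=|C|$. Let $M$ be the $C\times N[C]$ matrix with a random entry at $(u,v)$ whenever $v\in N[u]$. Let $e(s)$ be $q$ minus the rank of the columns outside $N[s]$. By K\H{o}nig's theorem, w.h.p.
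\[e(s)=\max_{X\subseteq C}\bigl(|X|-|N[X]\setminus N[s]|\bigr).\]
A maximizer contains $s$, so $e(s)=|N[s]|-\kappa_C(s)$. It suffices to compute $e$ on $T$. The column sets of two terminals differ in at most $d$ places, so the hypothesis gives $e(s)\le2d$ for all $s\in T$.

Drop the columns that lie in $N[s]$ for every $s\in T$. Compress the columns that lie in no such $N[s]$, following \cite{CKL}. To do so, create $2q$ new columns, and add each old column to $\Theta(\log n)$ random new ones with random coefficients. A fixed basis of the old columns has at most $q$ members, so w.h.p.\ it can be greedily matched to distinct new columns. Some choice of coefficients then preserves the column space, and so a random choice does w.h.p.

At most $|T|d$ other columns remain. Append $2d$ uniformly random columns. The resulting matrix $M'$ has $\tO(q)$ columns.

Let $D_s$ be the diagonal $0/1$ matrix that selects the compressed columns and the remaining original columns outside $N[s]$. Fix $s_0\in T$, and let $D_*$ select the columns of $D_{s_0}$ together with the appended ones. Take a uniformly random matrix $P$ with $q$ columns. W.h.p.\ $A_s=M'D_sP$ has nullity $e(s)$, and $A_*=M'D_*P$ is invertible.

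The matrix $D_s-D_*$ has at most $3d$ nonzero entries. Let $J_s$ be their indices and $E_s$ the corresponding invertible diagonal block. Compare the two Schur complements of
\[\begin{pmatrix}A_*&M'[\cdot,J_s]\\P[J_s,\cdot]&-E_s^{-1}\end{pmatrix}.\]
They show that $A_s$ has the same nullity as $E_s^{-1}+(PA_*^{-1}M')[J_s,J_s]$. Compute $PA_*^{-1}M'$ once, in $\hO(q^\omega)$ work. All the nullities then take $\hO(|T|d^\omega)=\hO(q^\omega)$ work in parallel.
\end{proof}

\end{document}
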